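# PBW degenerations beyond types A and C: the orthogonal case and a counterexample in type E

Claude

*Autonomous unpublished manuscript*

**Abstract.** For all orthogonal Lie algebras we determine the defining relations and graded characters of the PBW-graded irreducible modules, and we prove the Cartan embedding property. We deduce that the degenerate flag varieties of types B and D are flat, projectively normal degenerations with rational singularities. In types $E_6$, $E_7$ and $E_8$ we show that the Cartan embedding and flatness both fail, and that no analogue of the Feigin–Fourier–Littelmann lattice polytopes exists.

## 1. Introduction

Let $\mathfrak g=\mathfrak n^-\oplus\mathfrak b$ be a complex simple Lie algebra, with simply connected group $G\supset B\supset T$. Filter the irreducible module $V(\lambda)$ by $V(\lambda)_{\le j}=U(\mathfrak n^-)_{\le j}v_\lambda$. The associated graded module is
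$$V^a(\lambda)=S(\mathfrak n^-)/I(\lambda).$$
The ideal $I(\lambda)$ is stable under the adjoint action $\circ$ of $B$ on $S(\mathfrak n^-)=S(\mathfrak g/\mathfrak b)$. Feigin's degenerate flag variety $\mathcal F^a(\lambda)$ is the closure of $\exp(\mathfrak g/\mathfrak b)[v_\lambda]$ in $\mathbb P(V^a(\lambda))$. Consider three statements.

* **(C)** The canonical map $V^a(\lambda+\mu)\to V^a(\lambda)\otimes V^a(\mu)$ is injective.
* **(R)** $I(\lambda)$ is generated by the spaces $U(\mathfrak n^+)\circ f_\alpha^{\lambda(h_\alpha)+1}$, $\alpha>0$.
* **(F)** $\mathcal F^a(\lambda)$ is a flat degeneration of $G/P\subset\mathbb P(V(\lambda))$. It is projectively normal and has rational singularities.

**Known results.** Feigin, Fourier and Littelmann proved (C) and (R) in types A and C [FFL1, FFL2]. They used monomial bases indexed by the lattice points of polytopes, which Ardila, Bliem and Salazar identified as marked chain polytopes [ABS]. In these types (F) is proved in [Fe, FF, FFiL]. Statements (C) and (F) also hold in type $G_2$ [Go, FFL3]. Extensions to other types are asked for in [ABS, §§4.3–4.4] and in [Fe].

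In the remaining types, the results I know cover special cases: multiples of certain fundamental weights [BD, BK], and low rank, such as $B_3$ [BK]. Makhlin's type B bases [M1] belong to a different, weighted filtration; see [Fo] for the present state of the problem. The analogue of (C) fails for some Demazure modules [M2], but I know of no earlier failure for irreducible modules.

**Theorem A.** *In types $B_n$ and $D_n$, statements (C), (R) and (F) hold for all dominant weights. The graded character of $V^a(\lambda)$ is given by formula (6.1) below.*

**Theorem B.** *Let $\mathfrak g$ have type $E_6$, $E_7$ or $E_8$, and let $\omega$ be the fundamental weight of the trivalent node.*

1. *The map $V^a(2\omega)\to V^a(\omega)\otimes V^a(\omega)$ is not injective.*
2. *$\mathcal F^a(\omega)$ and $G/P\subset \mathbb P(V(\omega))$ have different Hilbert polynomials, so the degeneration is not flat.*
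3. *There is no lattice polytope $\Pi\subset\mathbb R_{\ge0}^{\Phi^+}$ such that the lattice points of $\Pi$ and $2\Pi$ are the exponents of monomial bases of $V^a(\omega)$ and $V^a(2\omega)$.*

Thus (C) is now decided for every simple Lie algebra except $F_4$. I do not settle $F_4$, or (R) in type E. The proof of Theorem A does not use polytopes, and it does not construct monomial bases in types B and D.

## 2. Lowest-order terms

Let $R_\lambda\subset\mathbb C[\mathfrak n^-]$ be the space of polynomials $\xi\mapsto\varphi(\exp(\xi)v_\lambda)$, $\varphi\in V(\lambda)^*$. Let $A_\lambda$ be the span of their lowest-degree homogeneous parts. A product of spaces of polynomials always means the span of the products.

The vectors $\xi^iv_\lambda$ with $i\le j$ span $V(\lambda)_{\le j}$. Hence
$$A_\lambda=I(\lambda)^\perp=V^a(\lambda)^*.$$
Since $R_\lambda R_\mu=R_{\lambda+\mu}$, we have $A_\lambda A_\mu\subset A_{\lambda+\mu}$. This multiplication is dual to the map in (C), so
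$$\text{(C)}\iff A_\lambda A_\mu=A_{\lambda+\mu}.$$
The homogeneous coordinate ring of $\mathcal F^a(\lambda)$ is $\bigoplus_rA_\lambda^r$.

Put $\mathbb L=\bigoplus_jt^jV(\lambda)_{\le j}\subset V(\lambda)[t]$, so that $\mathbb L/t\mathbb L=V^a(\lambda)$. Let $\mathcal X\to\mathbb A^1$ be the closure of $G/P\times(\mathbb A^1\smallsetminus0)$ in $\mathbb P(\mathbb L)$. This family is flat. Its special fibre contains the limits of the points $\exp(t\xi)[v_\lambda]$, hence contains $\mathcal F^a(\lambda)$. If $A_\lambda^r=A_{r\lambda}$ for all $r$, the two have the same Hilbert polynomial, so $\mathcal X_0=\mathcal F^a(\lambda)$ as schemes.

## 3. Proof of Theorem B

Let $\mathfrak g$ have type $E_6$, with Bourbaki's numbering, so that $\omega=\omega_4$. Grade $\mathfrak g=\bigoplus_{i=-3}^3\mathfrak g_i$ by the coefficient of $\alpha_4$. Under the Levi subgroup,
$$\mathfrak g_{\pm1}\cong\mathbb C^2\otimes\mathbb C^3\otimes\mathbb C^3,\qquad \mathfrak g_{\pm2}\cong\mathbb C^3\otimes\mathbb C^3 .$$
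The roots of $\mathfrak g_3$ are the highest root $\theta$ and $\theta'=\theta-\alpha_2$. We have $\omega=\theta+\theta'$ and $(\omega,\omega)=6$, and we may take $v_\omega=e_\theta\wedge e_{\theta'}\in\Lambda^2\mathfrak g$.

Elements of $A_{r\omega}$ are polynomials on $\mathfrak g_{-1}\oplus\mathfrak g_{-2}\oplus\mathfrak g_{-3}$. If a monomial has degrees $d_1,d_2,d_3$ on these summands, define its *level* to be
$$2d_1+d_2=3(d_1+d_2+d_3)-(d_1+2d_2+3d_3).$$
The level depends only on the degree and the $T$-weight, so it grades $A_{r\omega}$.

**Lemma 3.1.** *All levels occurring in $A_\omega$ are at most $7$.*

*Proof.* Let $f\in A_\omega$ be a nonzero homogeneous weight vector. Differentiation along $\mathfrak g_{-3}$ preserves $A_\omega$ and the level. So we may assume that $f$ is killed by $\mathfrak g_{-3}$. Then $f$ has a single bidegree $(d_1,d_2)$.

A decomposable tensor $\xi\in\mathfrak g_{-1}$ is Levi-conjugate to a multiple of $f_{\alpha_4}$, so $\xi^2\in I(\omega)$. A general $2\times3\times3$ tensor is a sum of three decomposable ones, by diagonalizing a pencil of matrices. Hence $\xi^4\in I(\omega)$ for all $\xi\in\mathfrak g_{-1}$, and $d_1\le3$.

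The filtration $V(\omega)_{\le j}=U(\mathfrak g)_{\le j}v_\omega$ is stable under $\mathfrak p=\mathfrak g_{\ge0}$. Also $[\mathfrak g_3,\mathfrak g]\subset\mathfrak p$ and $\mathfrak g_3v_\omega=0$. So $\mathfrak g_3$ lowers the filtration by one. The $\mathfrak{sl}_2$-triples of $\theta$ and $\theta'$ therefore act on $V^a(\omega)$, with the raising operators in degree $-1$.

The element $f$ is a lowest weight vector of the dual module for both triples. If its weight is $-\nu$, then $(\nu,\theta)\ge0$ and $(\nu,\theta')\ge0$. Adding these gives $6-d_1-2d_2\ge0$. Hence $2d_1+d_2\le3+\frac32d_1\le\frac{15}2$. ∎

**Lemma 3.2.** *$A_{2\omega}$ contains a nonzero element of level at least $15$.*

*Proof.* Let $\mathfrak s_1,\mathfrak s_2,\mathfrak s_3$ be the commuting copies of $\mathfrak{sl}_3$ with simple roots $\{-\theta,\alpha_2\}$, $\{\alpha_1,\alpha_3\}$, $\{\alpha_6,\alpha_5\}$. Let $\mathrm{pr}_i$ be the projection to $\mathfrak s_i$ that is orthogonal for the Killing form $\kappa$. For $g\in G$ put
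$$c_i(g)=[\mathrm{pr}_i(ge_\theta),\mathrm{pr}_i(ge_{\theta'})],\qquad \varphi_i(g)=\kappa(c_i(g),c_i(g)).$$
Each $\varphi_i$ is quadratic in $gv_\omega$, so it is an element of $V(2\omega)^*$. It has weight zero. Let $\varphi=\varphi_2-\varphi_3$.

*The function $\varphi$ is nonzero.* Choose three mutually orthogonal roots $\beta_i$ of $\mathfrak g_2$, and put $g=\exp(\sum f_{\beta_i})$. Each $\beta_i$ has product $1$ with $\theta$ and with $\theta'$. So $ge_\theta$ and $ge_{\theta'}$ have components only in degrees $3,1,-1,-3$, and those of degree $-3$ are nonzero. As $\mathfrak s_2\subset\mathfrak g_0$, we get $c_2(g)=0$. On the other hand,
$$c_1(g)=[e_\theta+af_{\theta'},\,e_{\theta'}+bf_\theta]=bh_\theta-ah_{\theta'},\qquad ab\ne0 .$$
The $SL_2$ of $\alpha_2$ fixes $gv_\omega$, hence fixes $c_1(g)$. So $c_1(g)$ is a nonzero multiple of $h_\theta+h_{\theta'}$, and $\varphi_1\ne\varphi_2$. The rotation of the extended Dynkin diagram lies in the Weyl group and permutes the $\mathfrak s_i$ cyclically. Therefore $\varphi_2\ne\varphi_3$.

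*The function $\varphi$ vanishes to order at least $9$ at the base point.* Let $\xi=\xi_1+\xi_2+\xi_3$ with $\xi_i\in\mathfrak g_{-i}$, and let $e\in\mathfrak g_3$. Since $[\mathfrak g_{-3},\mathfrak g_3]\subset\mathfrak s_1$, for $i=2,3$ we have
$$\mathrm{pr}_i(\exp(\xi)e)=\mathrm{pr}_i[\xi_2,[\xi_1,e]]+O(\xi^3).$$
The spaces $\mathfrak g_{\pm2}$ are the off-diagonal $3\times3$ blocks of a subalgebra $\mathfrak{sl}_6$, whose traceless diagonal blocks are $\mathfrak s_2$ and $\mathfrak s_3$. View $x=\xi_2$, $y=[\xi_1,e_\theta]$ and $y'=[\xi_1,e_{\theta'}]$ as $3\times 3$ matrices. Up to a constant,
$$\varphi(\exp\xi)=\operatorname{tr}\big([xy,xy']^2\big)-\operatorname{tr}\big([yx,y'x]^2\big)+O(\xi^9).$$
The two traces are equal by cyclicity.

Since $\varphi$ has weight zero, its monomials satisfy $d_1+2d_2+3d_3=(2\omega,\omega)=12$. Its lowest part thus has level at least $27-12=15$. ∎

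The $r$-th power of this element lies in $A_{2r\omega}$ and has level at least $15r$. All levels in $A_\omega^{2r}$ are at most $14r$. So $A_\omega^{2r}\ne A_{2r\omega}$ for every $r\ge1$, which proves (1) and (2).

In (3), the vertices of $\Pi$ would have level at most $7$. All points of $2\Pi$ would then have level at most $14$, contradicting Lemma 3.2.

For $E_7$ and $E_8$, set to zero the coordinates of the roots outside the Levi subalgebra of type $E_6$. This ring homomorphism maps $A_{r\omega}$ onto the corresponding space for $E_6$, so (1) and (2) persist. For (3), pass to the face of $\Pi$ on which those coordinates vanish. ∎

## 4. The orthogonal case: generators

Put $p=n$ in type $D_n$ and $p=n+1$ in type $B_n$. Let $e_i,\bar e_i$ ($i\le n$) be hyperbolic pairs in the standard representation. In type B, let $\bar e_{n+1}$ span their orthogonal complement. Coordinates on $\mathfrak n^-$ are given by
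$$\xi e_i=\sum_{i<j\le n}\ell_{ji}e_j+\sum_{j\le p}a_{ji}\bar e_j ,$$
where $a$ is a skew-symmetric $p\times p$ matrix. Let $a^{(k)}$ be its upper left $k\times k$ block. Define three families of spaces of polynomials.

* For $k\le p$, let $\Sigma_k$ be the span of the principal Pfaffians of $a^{(k)}$, including $1$.
* For $k<n$, let $M_k$ be the span of all minors, including $1$, of the matrix with columns $i\le k$ and rows $\ell_{j\bullet}$ ($k<j\le n$) and $a_{j\bullet}$ ($j\le p$).
* For $k<n$, let $H_k$ be the space of linear combinations $\eta$ of minors of a $k\times k$ matrix that vanish on all skew matrices. Let $Q_k$ consist of the polynomials
$$q_\eta=\frac{d}{dt}\Big|_{t=0}\eta\big(a^{(k)}-t\,(a_{k+1,j}\,\ell_{k+1,i})_{j,i\le k}\big),\qquad\eta\in H_k .$$

Write $\varpi_k=\varepsilon_1+\dots+\varepsilon_k$. For
$$\lambda=\sum_{k<n}m_k\varpi_k+m\omega_n,\qquad m_k,m\ge0,\tag{4.1}$$
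put $C_\lambda=\Sigma_p^m\prod_{k<n}(M_k+Q_k)^{m_k}$. Every dominant weight has the form (4.1), up to the diagram automorphism in type D.

Give $\ell_{ji}$ the auxiliary degree $n+1-j$, and give $a_{ji}$ the auxiliary degree $0$. For a space $A$ of polynomials, let $\operatorname{top}A$ be the span of the parts of highest auxiliary degree of its elements. Then $\dim\operatorname{top}A=\dim A$.

**Lemma 4.1.** $C_\lambda\subset\operatorname{top}\big(A_{\omega_n}^m\prod_kA_{\varpi_k}^{m_k}\big)$.

*Proof.* In both types, the spinor variety is a family of maximal isotropic subspaces of $\mathbb C^{2p}$. The point $\exp(\xi)[v_{\omega_n}]$ is the graph of a skew matrix $a+O(\xi^2)$, up to rescaling the last row and column in type B. Hence $A_{\omega_n}=\Sigma_p$.

Let $k<n$. The subspace $\exp(\xi)\langle e_1,\dots,e_k\rangle$ is a graph over $\langle e_1,\dots,e_k\rangle$. Its component $X$ in $\langle e_i,\bar e_i:i\le k\rangle^\perp$ has rows $\ell_{j\bullet},a_{j\bullet}$ ($j>k$), up to $O(\xi^2)$. By isotropy, its component in $\langle\bar e_1,\dots,\bar e_k\rangle$ is $a'-\frac12\mathrm{Gram}(X)$, where $a'=a^{(k)}+O(\xi^2)$ is skew. The minors of the combined matrix span $R_{\varpi_k}$. So $M_k\subset A_{\varpi_k}$.

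Now let $\eta\in H_k$ be homogeneous of degree $r$. Then $\eta(a'-\frac12\mathrm{Gram}(X))$ has no terms of degree $\le r$. Its term of degree $r+1$ is the derivative of $\eta$ at $a^{(k)}$ along the quadratic part of $-\frac12\mathrm{Gram}(X)$. Modulo skew matrices, this direction is
$$-\sum_{k<s\le n}(a_{sj}\ell_{si})_{j,i},$$
plus a multiple of $(a_{n+1,j}a_{n+1,i})_{j,i}$ in type B. The summand $s=k+1$ has the highest auxiliary degree. So $q_\eta\in\operatorname{top}A_{\varpi_k}$.

Finally, $M_k$ and $\Sigma_p$ are graded by the auxiliary degree, and highest parts are multiplicative. ∎

The main step is the following proposition, which is proved in §§5–7.

**Proposition 4.2.** *There is a projective variety $\widehat Y$ with rational singularities, and there are globally generated line bundles $\mathcal L_\lambda$ on it, additive in $\lambda$, such that*
$$H^0(\widehat Y,\mathcal L_\lambda)=C_\lambda,\qquad H^{>0}(\widehat Y,\mathcal L_\lambda)=0,\qquad \dim C_\lambda=\dim V(\lambda).$$

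In type D the weight $\varpi_{n-1}=\omega_{n-1}+\omega_n$ is not fundamental, so we need one more lemma.

**Lemma 4.3.** *In type $D_n$, $A_{\omega_{n-1}}A_{\omega_n}=A_{\varpi_{n-1}}$.*

*Proof.* Let $E=\langle e_i,\bar e_i:i<n\rangle$ and $\mathfrak k=\mathfrak{so}(E)\oplus\mathfrak{so}_2$. In the Grassmannian of isotropic $(n-1)$-planes, the corresponding orbit of the base point is given by $\ell_{n\bullet}=a_{n\bullet}=0$. On each $T$-weight space of sections, the order along this orbit is twice the order at the base point, minus a constant. So the two filtrations have the same associated graded spaces. Thus $\mathfrak k$ acts on the three spaces in the lemma, and multiplication is equivariant.

The module $\Lambda^{n-1}\mathbb C^{2n}$ is the sum of five pairwise non-isomorphic irreducible $\mathfrak k$-modules:
$$\Lambda_+^{n-1}E,\quad\Lambda_-^{n-1}E,\quad\Lambda^{n-2}E\otimes e_n,\quad\Lambda^{n-2}E\otimes\bar e_n,\quad\Lambda^{n-3}E .$$
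Their duals contain sections with lowest parts
$$1,\quad\ell_{n1}a_{n1},\quad\ell_{n1},\quad a_{n1},\quad\ell_{n1}a_{n2}-\ell_{n2}a_{n1}.$$
All five lie in the product, since $1,\ell_{ni}\in A_{\omega_{n-1}}$ and $1,a_{ni}\in A_{\omega_n}$. ∎

**Proof of (C) and (F).** Comparing dimensions in Lemma 4.1 and Proposition 4.2 gives
$$A_\lambda=A_{\omega_n}^m\prod_kA_{\varpi_k}^{m_k},\qquad\operatorname{top}A_\lambda=C_\lambda .$$
With Lemma 4.3 and the diagram automorphism, every $A_\lambda$ is the product of the spaces of its fundamental summands. This is (C), and flatness follows by §2.

The auxiliary degree filters $\bigoplus_rA_{r\lambda}$. The associated graded ring $\bigoplus_rH^0(\widehat Y,\mathcal L_\lambda^r)$ is a normal domain, so $\bigoplus_rA_{r\lambda}$ is normal. Let $\rho$ be the map from $\widehat Y$ to the Proj of the graded ring. The vanishing in Proposition 4.2 gives $R\rho_*\mathcal O=\mathcal O$, so this Proj has rational singularities [Kov]. It is a flat limit of $\mathcal F^a(\lambda)$, which therefore has rational singularities too [El]. ∎

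## 5. A Bott–Samelson variety

We work in a larger orthogonal group. The idea of enlarging the group comes from the work of Cerulli Irelli and Lanini in types A and C [CL].

Put $d=n+p-1$. Take a $2d$-dimensional orthogonal space with hyperbolic pairs $u_i,\bar u_i$ ($1\le i\le p$) and $w_j,\bar w_j$ ($2\le j\le n$). Set
$$(x_1,\dots,x_d)=(w_2,\dots,w_n,\bar u_p,\dots,\bar u_2,u_1),\qquad F_j=\langle x_1,\dots,x_j\rangle .$$
Then $x_{d-k}=\bar u_{k+1}$, and $F_{d-k}^\perp/F_{d-k}$ is identified with $E_k=\langle u_i,\bar u_i:i\le k\rangle$.

Let $Y$ parametrize families of isotropic subspaces $G_{k,j}$ of dimension $k+j$, for $1\le k<p$ and $k-1\le j\le d-1-k$, such that
$$G_{k-1,j}\subset G_{k,j}\subset G_{k,j+1}.$$
The boundary conventions are $G_{0,j}=F_j$ and $G_{k,d-k}=\tilde U_k$. Here $\tilde U_1=F_d$, and $\tilde U_{k+1}$ is the maximal isotropic subspace other than $\tilde U_k$ that contains $G_{k,d-1-k}$.

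Choosing the $G_{k,j}$ with $k$ increasing and $j$ decreasing exhibits $Y$ as a tower of $\mathbb P^1$-bundles. It is a Bott–Samelson variety of type $D_d$. The $k$-th block of its word is a spin node followed by $d-2,d-3,\dots,2k-1$, and the two spin nodes alternate from block to block.

The boundary divisors $D_{k,j}=\{G_{k,j}=G_{k-1,j+1}\}$ have simple normal crossings. Their intersections, which we call *strata*, are irreducible and stable under the Borel subgroup fixing $F_\bullet$. Composing the maps $G_{i-1,j+1}/G_{i-1,j}\to G_{i,j+1}/G_{i,j}$ shows that
$$\text{the section }x_{j+1}\text{ of }G_{k,j+1}/G_{k,j}\text{ has divisor }D_{1,j}+\dots+D_{k,j}.\tag{5.1}$$
For $j=d-1-k$, call this section $z_k$ and its divisor $Z_k$. Different $Z_k$ have no common component. Put $\Delta_k=Z_1+\dots+Z_k$.

Define bundles of rank $k$:
$$V_k=G_{k,k-1}/F_{k-1},\qquad U_k=\tilde U_k/F_{d-k}\subset E_k,\qquad N_k=G_{k,d-1-k}/F_{d-1-k}\subset U_{k+1}.$$
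For $k<n$ let $L_k=\det V_k^*$. For $k\le p$ let $S_k$ be the spinor line bundle of $\tilde U_k$, so that $S_k^2=\det U_k^*$.

The form pairs $U_{k+1}/N_k$ with $\tilde U_k/G_{k,d-1-k}$, and the map $N_k\to U_k$ has determinant $z_k$. As $\operatorname{Pic}Y$ is torsion free, it follows that
$$U_{k+1}/N_k=\mathcal O(-Z_k),\qquad\mathcal O(Z_k)=S_{k+1}S_k^{-1}.\tag{5.2}$$

Put $c_i=u_i+\sum_j\ell_{ji}w_j+\sum_ja_{ji}\bar u_j$. The formula $G_{k,j}=F_j+\langle c_1,\dots,c_k\rangle$ defines an injective map $\mathfrak n^-\to Y$. Both varieties are smooth of the same dimension, so it is an open embedding. On this cell, the Plücker coordinates of $V_k$ span $M_k$, and the spinor coordinates of $U_k$ span $\Sigma_k$.

We use the theorem of Lakshmibai, Littelmann and Magyar [LLM]; see also [LT]. On a Bott–Samelson variety, a product of nonnegative powers of the fundamental line bundles attached to the letters has no higher cohomology. Its sections are spanned by products of sections pulled back from the corresponding Grassmannians, and their character is given by Demazure operators. Thus, for nonnegative exponents,
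$$H^0\Big(Y,\prod L_k^{r_k}\prod S_k^{s_k}\Big)=\prod M_k^{r_k}\prod\Sigma_k^{s_k},\qquad H^{>0}=0.\tag{5.3}$$

**Lemma 5.1.** *Let $k<n$. Then $Q_k\subset H^0(Y,L_k(Z_k))$. There is a section $h_k$ of $L_k(Z_k)S_{k+1}^{-2}$ on $Z_k$ such that*
$$Q_k|_{Z_k}=h_k\cdot\Sigma_{k+1}^2|_{Z_k}.$$
*It does not vanish identically on any stratum of $\Delta_k$ contained in $Z_k$.*

*Proof.* Write $\Lambda^kE_k=\Lambda_+\oplus\Lambda_-$. The summands are spanned by the Plücker vectors of the two families of maximal isotropic subspaces, with $U_k$ in the first family. Then $H_k$ is the annihilator of $\Lambda_+$.

Let $\iota:V_k\to N_k$ be the natural map, let $\ell:V_k\to\mathcal O$ be the coefficient of $x_k=w_{k+1}$, and let $\mathrm{pr}:E_{k+1}\to E_k$ be the projection. For a local section $u$ of $U_{k+1}$, consider
$$\frac d{dt}\Big|_{t=0}\eta\big(\Lambda^k(\mathrm{pr}\circ(\iota+t\,\ell\otimes u))\big).$$
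This is linear in $u$. It vanishes for $u\in N_k$, because $\mathrm{pr}(N_k)\subset U_k$. By (5.2) it defines a section of $L_k(Z_k)$. On the cell, taking $u=c_{k+1}$ identifies it with $q_\eta$.

On $Z_k$ we have $\bar u_{k+1}\in N_k$. So $U'=\mathrm{pr}(U_{k+1})=U_{k+1}/\langle\bar u_{k+1}\rangle$ is maximal isotropic in $E_k$, in the family opposite to $U_k$. Our section restricts to $h_k\,\eta(\det U')$, where $h_k$ is the determinant of
$$(\iota,\ell):V_k\to N_k/\langle\bar u_{k+1}\rangle\oplus\mathcal O .$$
The sections $\eta(\det U')$ span the Plücker coordinates of $U'$. These are the restrictions of the Plücker coordinates of $U_{k+1}$, which span $\Sigma_{k+1}^2$.

A general point of a stratum of $\Delta_k$ lies on no $D_{i,j}$ with $j<d-1-k$. By (5.1), $\iota$ is an isomorphism there. If the point is on $Z_k$, then $h_k\ne0$ exactly when $\ell(\iota^{-1}\bar u_{k+1})\ne0$. The Borel element $x_{d-k}\mapsto x_{d-k}+sx_k$ preserves the stratum and adds $s$ to this number. ∎

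## 6. Blowing up the base loci

Inside $H^0(Y,L_k(Z_k))$, the space of polynomials $M_k+Q_k$ is $z_kM_k+Q_k$. By Lemma 5.1 its base ideal is $J_k=(z_k,h_k)$, where $h_k$ is lifted locally to $Y$.

Put $Y^{(n)}=Y$. For $k=n-1,\dots,1$, let $Y^{(k)}$ be the blow-up of $Y^{(k+1)}$ along $J_k$. Let $\mathcal N_k$ be the line bundle on $Y^{(k)}$ generated by $M_k+Q_k$. We omit pullbacks from the notation, and define
$$\widehat Y=Y^{(1)},\qquad\mathcal L_\lambda=S_p^m\prod_k\mathcal N_k^{m_k}.$$

Recall that a pair is *dlt* if it is log canonical and has simple normal crossings at the generic point of each log canonical (lc) centre. For a dlt pair with reduced boundary, the lc centres are the components of the intersections of boundary divisors. They are normal and have the expected codimension [Kol, Thm. 4.16]. The underlying variety has rational singularities [KM, Thm. 5.22].

**Lemma 6.1.** *$Y^{(k)}$ is a normal local complete intersection, and $(Y^{(k)},\Delta_{k-1})$ is dlt. The map $Y^{(k)}\to Y$ is an isomorphism near the generic point of every lc centre.*

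*Proof.* This is clear for $k=n$. Assume it for $k+1$, and let $W=\{z_k=h_k=0\}\subset Y^{(k+1)}$. By Lemma 5.1, $W$ contains no lc centre. So $W$ has codimension two, and each of its generic points lies on exactly one component of $Z_k$. That component is normal and locally Cartier there. Hence $Y^{(k+1)}$ is smooth at such a point, with $z_k$ as a coordinate.

The blow-up $\pi$ is locally the hypersurface $z_k\alpha=h_k\beta$ in $Y^{(k+1)}\times\mathbb P^1$. So it is a local complete intersection. Differentiating in $z_k$ shows that it is smooth at the generic points of the exceptional divisor $\mathcal E$. It is therefore normal.

We have $K_{Y^{(k)}}=\pi^*K_{Y^{(k+1)}}+\mathcal E$ and $\pi^*Z_k=Z'+\mathcal E$, where $Z'=\{\beta=0\}$ is Cartier. Thus
$$K_{Y^{(k)}}+Z'+\Delta_{k-1}=\pi^*(K_{Y^{(k+1)}}+\Delta_k).$$
Since $W$ contains no lc centre, $\pi$ is an isomorphism at the generic point of each lc centre of the pair on the left. That pair is therefore dlt. Removing $Z'$ preserves these properties. ∎

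In particular, $\widehat Y$ has rational singularities.

For $I\subset\{1,\dots,k-1\}$, let $Y_I^{(k)}$ be the intersection of the $Z_i$, $i\in I$, in $Y^{(k)}$. It is a local complete intersection, and for $I\neq\emptyset$ its components are lc centres. So Lemmas 5.1 and 6.1 show that $z_k,h_k$ is a regular sequence on $Y_I^{(k+1)}$.

**Lemma 6.2.** *Let $I\subset\{1,\dots,k-1\}$. Let $\mathcal M$ be a line bundle as in (5.3), in which $S_{i+1}$ has positive exponent for each $i\in I$. Then $\mathcal M\prod_{j\ge k}\mathcal N_j^{m_j}$ has no higher cohomology on $Y_I^{(k)}$. Its sections are spanned by $H^0(Y,\mathcal M)\prod_{j\ge k}(M_j+Q_j)^{m_j}$.*

*Proof.* Use descending induction on $k$. For $k=n$, take the Koszul resolution of $\mathcal M|_{Y_I}$. Its terms are sums of the bundles $\mathcal M\prod_{i\in I'}S_iS_{i+1}^{-1}$, $I'\subset I$. All of these are covered by (5.3), which gives both claims.

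Now let $k<n$, and push forward along $Y_I^{(k)}\to Y_I^{(k+1)}$. This is the blow-up of a regular sequence, so
$$R\pi_*\mathcal N_k^{m_k}=J_k^{m_k}\,L_k(Z_k)^{m_k}.$$
Filter this sheaf by the ideals $z_k^{m_k-c}J_k^c$, $0\le c\le m_k$. The bottom piece is $L_k^{m_k}$ on $Y_I^{(k+1)}$. For $c\ge1$, division by $z_k^{m_k-c}h_k^c$ identifies the $c$-th quotient with
$$L_k^{m_k-c}S_{k+1}^{2c}\quad\text{on }Y^{(k+1)}_{I\cup\{k\}} .$$
By Lemma 5.1, the space $M_k^{m_k-c}Q_k^c$ lies in the $c$-th step and maps onto the restriction of $M_k^{m_k-c}\Sigma_{k+1}^{2c}$. After tensoring with the remaining factors, the induction hypothesis applies to every piece. Both claims follow. ∎

For $k=1$ this proves the first two assertions of Proposition 4.2.

The proof also computes the character. Give $\ell_{ji}$ the weight $qy_j/y_i$ and $a_{ji}$ the weight $q/(y_iy_j)$, with $y_{n+1}=1$. This torus action extends to $Y$, and all the constructions are equivariant. The section $z_k$ is the polynomial $1$. The section $h_k$ has weight $y_{k+1}^2$: if $\eta$ is the $(k,k)$ entry, then $q_\eta=-a_{k+1,k}\ell_{k+1,k}$ restricts to $\pm h_ka_{k+1,k}^2$. Once we know that $C_\lambda=\operatorname{top}A_\lambda$, we therefore obtain

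$$\operatorname{ch}_qV^a(\lambda)=y^\lambda\sum_{c,\tau}(-1)^{|\tau|}\prod_{k<n}y_{k+1}^{2c_k}\;\operatorname{ch}\Big(\Sigma_p^m\prod_{k<n}M_k^{m_k-c_k}\,\Sigma_{k+1}^{2c_k-\tau_k}\,\Sigma_k^{\tau_k}\Big).\tag{6.1}$$

The sum is over $0\le c_k\le m_k$ and $0\le\tau_k\le\min(1,c_k)$. Each character on the right is a generalized Demazure character, by (5.3). For example, for $\mathfrak{so}_6$ and $\lambda=\varpi_1+\varpi_2$, the four values of $c$ contribute the dimensions $44+6+11+3=64$.

## 7. The dimension count

Put $\zeta_k=[\mathcal O(Z_k)]$ in K-theory, and let
$$\Phi_k=L_k^{m_k}+(1-\zeta_k^{-1})\sum_{c=1}^{m_k}L_k^{m_k-c}S_{k+1}^{2c}.$$
By §6, $\dim C_\lambda=\chi(Y,S_p^m\,\Phi_1\cdots\Phi_{n-1})$. We show that this equals $\dim V(\lambda)$.

**Step 1: the spinors.** Let $\mathcal T_k$ parametrize sequences $(\tilde U_k,\dots,\tilde U_p)$ of maximal isotropic subspaces in which consecutive terms meet in dimension $d-1$. We require that $F_{d-i}\subset\tilde U_i$, and that $U_i$ lies in the family of $\langle u_1,\dots,u_i\rangle$. Then $\mathcal T_k$ is a tower of projective bundles over the spinor variety of $E_k$.

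The map $\pi:\mathcal T_k\to\mathcal T_{k+1}$ is the blow-up of $\Gamma=\{\bar u_{k+1}\in U_{k+1}\}$, with exceptional divisor $z_k=0$. To see this, write $U_{k+1}$ near a point of $\Gamma$ as the graph of a skew matrix. Then $\Gamma$ is the locus where the column of $\bar u_{k+1}$ vanishes, and choosing $U_k$ means choosing a line that contains this column.

So $\Gamma$ is smooth of codimension $k$, with normal bundle $(U_{k+1}/\langle\bar u_{k+1}\rangle)^*$. Write $\zeta=\zeta_k$, $\sigma=S_{k+1}^2$ and $\gamma=[\mathcal O_\Gamma]$. Then
$$\pi_*\zeta^{-1}=1-\gamma,\qquad\pi_*\zeta^j=1\ \ (0\le j<k),\qquad\pi_*\zeta^k=1+(-1)^{k-1}\sigma\gamma.\tag{7.1}$$

**Step 2: a tower of zero loci.** Put $X_n=\mathcal T_1$. On it let $V_n=U_n$ in type D and $V_n=N_n$ in type B. For $k<n$, let $X_k\subset\mathrm{Gr}(k,V_{k+1}\oplus\mathcal Ox_k)$ be the zero scheme, over $X_{k+1}$, of the composite
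$$V_k\to V_{k+1}\to U_{k+1}/N_k ,$$
where $V_k$ is the tautological bundle.

A point of $X_1$ is a point of $\mathcal T_1$ together with subspaces $\tilde V_1\subset\dots\subset\tilde V_n$, where $\dim\tilde V_k=2k-1$ and $F_{k-1}\subset\tilde V_k\subset\tilde U_k$, and where $\tilde V_n=\tilde U_n\cap\tilde U_p$. Setting $\tilde V_k=G_{k,k-1}$ defines a map $Y\to X_1$.

*This map is surjective.* Given a point of $X_1$, define
$$K_{k,j}=\begin{cases}\tilde V_{j+1}\cap\tilde U_k\cap\dots\cap\tilde U_j,&j\le n-1,\\ \tilde U_k\cap\dots\cap\tilde U_{d-j},&j\ge n-1.\end{cases}$$
The two formulas agree for $j=n-1$. These spaces contain $F_j$ and increase with both indices. Since consecutive $\tilde U_i$ meet in codimension one, $\dim K_{k,j}\ge k+j$. Also $K_{k,k-1}=\tilde V_k$ and $K_{k,d-1-k}=\tilde U_k\cap\tilde U_{k+1}$.

Put $G_{k,k-1}=\tilde V_k$. For increasing $k$ and $j\ge k$, choose $G_{k,j}\subset K_{k,j}$ of dimension $k+j$ containing $G_{k-1,j}+G_{k,j-1}$. This is possible because both summands contain $G_{k-1,j-1}$ as a hyperplane. The result is a preimage in $Y$.

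It follows that $X_1$ is irreducible of dimension at most $\dim Y=\binom p2+\binom n2$, which is its expected dimension. Each map $X_k\to X_{k+1}$ is onto, with fibres of dimension at least $k$. So every $X_k$ is a local complete intersection of the expected dimension. Generically it is a tower of projective bundles, so it is reduced.

Thus $X_1$ is the reduced image of $Y$ in a product of Grassmannians. By (5.3), $\chi(Y,\mathcal M)=\chi(X_1,\mathcal M)$ for monomials $\mathcal M$ in the $L_k,S_k$ with all exponents large. Both sides are polynomials in the exponents, so the equality always holds.

**Step 3: integration.** We use plethystic notation for Schur functions. For a partition $\nu$ with at most $k$ rows, the Koszul complex and Bott's theorem give
$$(X_k\to X_{k+1})_*\,s_\nu[V_k^*]=\sum_{j=0}^k(-\zeta)^js_{\nu/1^j}[W]=s_\nu[W-\zeta],\qquad W=V_{k+1}^*+1.\tag{7.2}$$

Let $\mu^{(k)}=\sum_{i\le k}m_i\varpi_i$, and write $\mu=\mu^{(k)}$. By (7.2), the class $s_{\mu^{(k-1)}}[V_k^*]\,\Phi_k$ pushes forward to
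$$s_\mu[W-\zeta]+(1-\zeta^{-1})\sum_{c=1}^{m_k}\sigma^cs_{\mu-c^k}[W-\zeta].\tag{7.3}$$
Here $\mu-c^k$ is obtained by removing $c$ columns of height $k$. We put $s_{\mu-c^k}=0$ for $c>m_k$.

The class (7.3) is a combination of Schur functions of $V_{k+1}^*$ with coefficients in $K(\mathcal T_k)$. By (7.2), the remaining multiplications and integrations turn each of these Schur functions into a class pulled back from $\mathcal T_{k+1}$. By the projection formula, we may therefore apply $\pi_*$ to the coefficients without changing the Euler characteristic.

By (7.1), the first term of (7.3) becomes
$$s_\mu[W-1]-\sigma\gamma\,s_{\mu-1^k}[W].$$
The second term becomes the telescoping sum
$$\gamma\sum_{c=1}^{m_k}\big(\sigma^cs_{\mu-c^k}[W]-\sigma^{c+1}s_{\mu-(c+1)^k}[W]\big)=\sigma\gamma\,s_{\mu-1^k}[W].$$
The total is $s_\mu[V_{k+1}^*]$. By induction on $k$,
$$\dim C_\lambda=\chi\big(\mathcal T_n,\;S_p^m\,s_\mu[V_n^*]\big),\qquad\mu=\mu^{(n-1)} .$$

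In type D, $\mathcal T_n$ is the spinor variety and $V_n$ is its tautological bundle. So this number is $\dim V(\lambda)$ by the Borel–Weil theorem.

In type B, $V_n^*=U_{n+1}^*-\zeta_n$. Since $\mu$ has fewer than $n$ rows, (7.1) shows that $s_\mu[V_n^*]$ pushes forward to $s_\mu[U_{n+1}^*-1]$ on $\mathcal T_{n+1}\cong OG(n,2n+1)$. There $U_{n+1}-1$ is the class of the tautological bundle, and Borel–Weil again gives $\dim V(\lambda)$.

This proves Proposition 4.2, and with it (C), (F) and (6.1). ∎

## 8. The defining relations

The last part of Theorem A follows from a statement valid in every type.

**Proposition 8.1.** *If $\bigoplus_rA_{r\lambda}$ is normal and generated in degree one, then (R) holds for $\lambda$.*

*Proof.* Let $J\subset I(\lambda)$ be the ideal generated by the elements in (R), and let $0\ne f\in J^\perp$. We must show that $f\in A_\lambda$. The polynomial $f$ is a function on $\Omega=\mathfrak g/\mathfrak p$. For each $\alpha>0$, it has degree at most $\lambda(h_\alpha)$ on every line with direction in $B\cdot f_\alpha$.

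Put $X=\mathcal F^a(\lambda)=\mathcal X_0$. Then $\Omega$ is the open subset of $X$ where the section $1\in A_\lambda$ is nonzero. Let $D$ be a component of $X\smallsetminus\Omega$. By normality, it is enough to show that the pole order of $f$ along $D$ is at most the vanishing order of the section $1$.

Take a general point $x\in D$. The family $\mathcal X$ is smooth at $x$, so $x$ is the limit of a point of $(G/P)(\mathbb C((t)))=(G/P)(\mathbb C[[t]])$. By the Bruhat decomposition, this point is $g\,wP$, with $w$ in the Weyl group, $g\in G(\mathbb C[[t]])$ and $g(0)\in B$.

Such a $g$ is a product of an element of $\exp(t\mathfrak n^-[[t]])$ and an element of $B(\mathbb C[[t]])$. So it preserves the completion of $\mathbb L$, and it acts on $X$ through some $\bar g\in\exp(\mathfrak g/\mathfrak b)\rtimes B$. Hence $x=\bar gx_w$, where $x_w$ is the limit of the constant section $wP$. This connected group preserves $D$. So $X$ and $D$ are smooth at $x_w$, and no other boundary component passes through $x_w$.

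The $T$-weights on the relative tangent space are constant along the section $wP$. So the weights of $T_{x_w}X$ are pairwise non-proportional roots. Let $\chi$ be the weight normal to $D$. Near $x_w$, the fixed locus of $(\ker\chi)^\circ$ is a smooth curve transversal to $D$. It meets $\Omega$, so it lies on the closure $C$ of the line $\mathbb Cf_\alpha\subset\Omega$, where $\alpha=\pm\chi$.

Let $b>0$ be maximal with $f_\alpha^bv_\lambda\ne0$ in $V^a(\lambda)$. Then $x_w=[f_\alpha^bv_\lambda]$, so $w\lambda=\lambda-b\alpha$. Comparing norms gives $b=\lambda(h_\alpha)$. The section $1$ vanishes to order $b$ on $C$ at $x_w$, hence to order $b$ along $D$.

The curve $\bar gC$ is the closure of a line with direction in $B\cdot f_\alpha$. It meets $D$ transversally at the general point $x$. So the pole order of $f$ along $D$ is its degree on this line, which is at most $b$. ∎

The hypothesis of the proposition was verified in §4 for types B and D. This completes the proof of Theorem A.

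## References

* [ABS] F. Ardila, T. Bliem, D. Salazar, *Gelfand–Tsetlin polytopes and Feigin–Fourier–Littelmann–Vinberg polytopes as marked poset polytopes*, J. Combin. Theory Ser. A 118 (2011).
* [BD] T. Backhaus, C. Desczyk, *PBW filtration: Feigin–Fourier–Littelmann modules via Hasse diagrams*, J. Lie Theory 25 (2015).
* [BK] T. Backhaus, D. Kus, *The PBW filtration and convex polytopes in type B*, J. Pure Appl. Algebra 223 (2019).
* [CL] G. Cerulli Irelli, M. Lanini, *Degenerate flag varieties of type A and C are Schubert varieties*, IMRN (2015).
* [El] R. Elkik, *Singularités rationnelles et déformations*, Invent. Math. 47 (1978).
* [Fe] E. Feigin, *$\mathbb G_a^M$ degeneration of flag varieties*, Selecta Math. 18 (2012).
* [FF] E. Feigin, M. Finkelberg, *Degenerate flag varieties of type A: Frobenius splitting and BW theorem*, Math. Z. 275 (2013).
* [FFiL] E. Feigin, M. Finkelberg, P. Littelmann, *Symplectic degenerate flag varieties*, Canad. J. Math. 66 (2014).
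* [FFL1] E. Feigin, G. Fourier, P. Littelmann, *PBW filtration and bases for irreducible modules in type $A_n$*, Transform. Groups 16 (2011).
* [FFL2] E. Feigin, G. Fourier, P. Littelmann, *PBW filtration and bases for symplectic Lie algebras*, IMRN (2011).
* [FFL3] E. Feigin, G. Fourier, P. Littelmann, *Favourable modules: filtrations, polytopes, Newton–Okounkov bodies and flat degenerations*, Transform. Groups 22 (2017).
* [Fo] G. Fourier, *Makhlin polytopes are Demazure string polytopes*, arXiv:2608.23431.
* [Go] A. Gornitskii, *Essential signatures and canonical bases of irreducible representations of the group $G_2$*, Math. Notes 97 (2015).
* [KM] J. Kollár, S. Mori, *Birational Geometry of Algebraic Varieties*, Cambridge, 1998.
* [Kol] J. Kollár, *Singularities of the Minimal Model Program*, Cambridge, 2013.
* [Kov] S. Kovács, *A characterization of rational singularities*, Duke Math. J. 102 (2000).
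* [LLM] V. Lakshmibai, P. Littelmann, P. Magyar, *Standard monomial theory for Bott–Samelson varieties*, Compositio Math. 130 (2002).
* [LT] N. Lauritzen, J. F. Thomsen, *Line bundles on Bott–Samelson varieties*, J. Algebraic Geom. 13 (2004).
* [M1] I. Makhlin, *FFLV-type monomial bases for type B*, Algebr. Comb. 2 (2019).
* [M2] I. Makhlin, *PBW degenerate Schubert varieties: Cartan components and counterexamples*, arXiv:1904.03721.
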